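# Bounded steady flows for a subcritical stream over an arbitrary bed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that a planar stream of ideal fluid with a free surface has a steady state over every sufficiently small smooth bed if and only if its Froude number differs from 1. No decay or periodicity is required of the bed, and in the resonant subcritical regime we determine the optimal size of the response. The proof combines a centre manifold reduction with the dual Nehari method.

## 1. Introduction

We study steady irrotational flows of a heavy fluid over a given bed $y=b(x)$, that is, solutions of the free boundary problem

$$
\begin{cases}
\Delta\psi=0&\text{in }\Omega=\{b(x)<y<1+\eta(x)\},\\
\psi=0&\text{on }y=b(x),\\
\psi=1,\quad |\nabla\psi|^2+2F^{-2}\eta=1&\text{on }y=1+\eta(x).
\end{cases}\tag{1.1}
$$

The flux and the Bernoulli constant are those of the uniform stream $\psi=y$, whose Froude number is $F>0$. By a *steady flow* we mean a solution with $\eta\in C^2(\mathbb R)$, $\psi-y\in C^2_b(\overline\Omega)$ and $\inf\psi_y>0$. Here $C^n_b$ denotes the $C^n$ functions which are bounded together with their derivatives. The only assumption on the bed is the smallness of

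$$\|b\|:=\max_{0\le j\le 8}\ \sup_{x\in\mathbb R}|b^{(j)}(x)|.$$

Typical examples are almost periodic beds with arbitrary frequencies, and realizations of a bounded smooth random process.

**Theorem 1.1.** *Problem (1.1) has a steady flow for every $b$ with $\|b\|$ sufficiently small if and only if $F\ne1$. In this case the flow can be chosen so that*

$$
\|\psi-y\|_{C^2}\le C\begin{cases}\|b\|&\text{if }F>1,\\ \|b\|^{1/3}&\text{if }F<1,\ F\neq F_*,\\ \|b\|^{1/5}&\text{if }F=F_*,\end{cases}
$$

*where $F_*\approx0.695$ is defined in Section 3. The smallness threshold and $C$ depend only on $F$, and the exponents are optimal.*

The cases $F\ge1$ are classical, and the content of the theorem is the subcritical case $F<1$. The difficulty is already visible in Kelvin's linear theory [11, §246], which assigns to the bed $\varepsilon\cos\xi x$ the surface

$$\eta(x)=\frac{\varepsilon\,\xi\cos\xi x}{\xi\cosh\xi-F^{-2}\sinh\xi}.$$

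For $F<1$ the denominator vanishes at some $\xi=k>0$, so the linearized problem has in general no bounded solution. Nonlinear existence results have therefore relied on some structure of $b$. Periodic beds were studied by Moiseev [14], Krasovskii [8], Iguchi [5], and Craig and García-Azpeitia [3]. Localized obstacles, which shed a wave train downstream, were treated by Nalimov [15]; see also Mielke [12] for the approach by spatial dynamics. To our knowledge, existence over a bed with no decay or recurrence has remained open for every $F<1$. We prove in fact that each small Stokes wave persists over every sufficiently small bed, with a drifting phase but with nearly constant amplitude on the whole line (Theorem 2.1).

The main idea is taken from the work of Soave and Verzini [18] on the oscillator $\ddot u+g(u)=p(t)$, which develops the dual Nehari method of Ortega and Verzini [17] (see [16, 19] for the original method). These authors solve the equation between consecutive zeros, juxtapose the pieces, and maximize the total action over the positions of the zeros. Transferring zeros from a crowded region to a sparse one shows that a maximizing partition is evenly spread, however long the interval. Kunze and Ortega [9, 10] used related arguments for non-periodic twist maps, including maps with small twist. Three points have to be dealt with in order to apply this scheme to (1.1).

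First, the length of a wave must determine its amplitude. In Section 3 we show that, at fixed flux and Bernoulli constant, the wavelength of small Stokes waves is strictly monotone for *every* $F<1$. The leading coefficient changes sign at $F_*$, as Kozlov [7] noticed in another context. At that value we control the next coefficient by a transcendence argument.

Second, two pieces of fluid have to be matched along a whole cross-section, while a node provides a single parameter. In Section 4 we regard $x$ as time, following Kirchgässner [6], and use Mielke's theorem [13] to reduce (1.1) to a forced planar system. In Sections 5 and 6 we construct single waves with prescribed endpoints and study their action, by means of the Hamiltonian structure of the problem (cf. [1, 4]).

Third, all our waves have almost the same length, so a new node cannot be inserted in a single interval as in [18]. In Section 7 we transfer one wave between two long blocks instead. We then pass to the whole line, and finally use a periodic bed to show that the exponents are sharp.

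We make no claim about uniqueness or stability, and we have not tried to minimize the regularity of $b$.

## 2. Preliminaries

Let $\alpha=F^{-2}$. Given a steady flow, define the height function $h$ on $\mathbb R\times[0,1]$ by $\psi(x,h(x,p))=p$, and set

$$v=-\psi_x=\frac{h_x}{h_p},\qquad \sigma=\frac{1-|\nabla\psi|^2}{2}=\frac12-\frac{1+h_x^2}{2h_p^2},$$

regarded as functions of $(x,p)$. The chain rule gives $\Delta\psi=-(v_x+\sigma_p)$. Hence (1.1) is equivalent to

$$v_x+\sigma_p=0,\qquad h(x,0)=b(x),\qquad \sigma(x,1)=\alpha\eta(x),\qquad\text{where }\eta=h(\cdot,1)-1.\tag{2.1}$$

The norms $\|h-p\|_{C^2}$ and $\|\psi-y\|_{C^2}$ are comparable when one of them is small.

The necessity of $F\neq1$ follows at once. Since $\sigma\le\frac12(1-h_p^{-2})\le h_p-1$, we have

$$\frac{d}{dx}\int_0^1p\,v\,dp=-\sigma(x,1)+\int_0^1\sigma\,dp\le(1-\alpha)\eta-b.$$

If $\alpha=1$ and $b$ is a positive constant, this is incompatible with the boundedness of $v$.

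For $F<1$, let $k>0$ be the root of $k\coth k=\alpha$, and let

$$\Phi(p)=\frac{\sinh kp}{\sinh k},\qquad m=\begin{cases}1&\text{if }F\ne F_*,\\2&\text{if }F=F_*.\end{cases}$$

We write $\eta_a(\kappa(a)x)$ for the Stokes wave of amplitude $a$ over the flat bed, where $\eta_a$ is $2\pi$-periodic (Proposition 3.1). Our result for subcritical streams is the following.

**Theorem 2.1.** *Let $F<1$. There exist $r_0,c_0,C>0$, depending only on $F$, with the following property. If*

$$0<r\le r_0,\qquad 0<\delta\le r/20,\qquad 0<\varepsilon\le c_0\,r^{2m-1}\delta^2,\tag{h}$$

*then for every $b$ with $\|b\|\le\varepsilon$ there are a steady flow and a phase $\theta\in C^1(\mathbb R)$ such that*

$$\|\psi-y\|_{C^2}\le Cr,\qquad \|\eta-\eta_r\circ\theta\|_\infty\le C\delta,\qquad\|\theta'-\kappa(r)\|_\infty\le Cr^{2m-1}\delta.$$

The subcritical estimates of Theorem 1.1 follow by taking $\delta=r/20$ and $r$ a suitable multiple of $\|b\|^{1/(2m+1)}$.

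**Remark 2.2.** It suffices to treat $b=\varepsilon\beta$ for a fixed $\beta\in C^8_b$, with constants depending on $\beta$, provided the function $h$ we construct has finite $C^{2,1/2}$ norm.

Indeed, the unit ball of $C^8_b$ is separable in the topology of $C^8_{\rm loc}$. Let $(\beta_j)$ list a countable dense subset, each element infinitely often. Cut off $\beta_j$ between $[-j,j]$ and $[-j-1,j+1]$, uniformly in $C^8$, and let $\beta$ be a sum of translates of these functions with disjoint supports. Every $b$ with $\|b\|\le\varepsilon$ is then a local limit of translates of $\varepsilon\beta$.

By the Ascoli–Arzelà theorem, the corresponding translates of $h$ subconverge in $C^2_{\rm loc}$ to a solution of (2.1) over $b$. The phases subconverge in $C^1_{\rm loc}$ modulo $2\pi$, because $\theta''$ is bounded by (4.4) below. All the estimates pass to the limit.

From now on $b=\varepsilon\beta$, and $c,C$ denote positive constants depending only on $F$ and $\beta$.

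## 3. Existence and non-degeneracy of small Stokes waves

**Proposition 3.1.** *There is $F_*\in(0,1)$ such that the following holds for every $F<1$. For small $|a|$ there exist an even analytic function $\kappa(a)$ and a function $h_a(\theta,p)$, $2\pi$-periodic in $\theta$ and $C^{10}$ in $(a,\theta,p)$, such that $h_a(\kappa(a)x,p)$ solves (2.1) with $b=0$, and*

$$h_a=p+a\,\Phi(p)\cos\theta+O(a^2),\qquad \kappa(a)=k+\kappa_*a^{2m}+O(a^{2m+2}),\quad\kappa_*\ne0.$$

We set $\eta_a=h_a(\cdot,1)-1$.

*Proof.* **Step 1)** *Conformal variables.* For $D>0$ let $K_n=n\coth nD$. Let $\mathcal K$ be the operator which multiplies $\cos n\xi$ by $K_n$ and annihilates constants. If $Y=\sum_{n\ge1}Y_n\cos n\xi$ is small in $H^{20}$, the map

$$\mathcal Z(w)=w+\sum_{n\ge1}Y_n\frac{\sin nw}{\sinh nD}$$

is conformal on $0\le\operatorname{Im}w\le D$ and real on the real axis. On the upper boundary, $\operatorname{Im}\mathcal Z=D+Y$ and $\mathcal Z'=1+\mathcal KY+iY'$. The relation $x+ih=\mathcal Z(\xi+iDp)/\kappa$ thus defines a harmonic stream function over the flat bed, with period $2\pi/\kappa$. The Bernoulli condition becomes

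$$(\nu-2Y)\big((1+\mathcal KY)^2+Y'^2\big)=\lambda,\tag{3.1}$$

where

$$\kappa^3-\alpha\lambda D^2=0,\qquad (2+1/\alpha)\kappa-2D-\nu=0.\tag{3.2}$$

The non-constant part of (3.1) has linearization $2(\nu\mathcal K-1)$ at $Y=0$, and $K_n$ increases strictly with $n$. Write $Y=s(\cos\xi+\tilde Y)$ with $\tilde Y\perp\cos\xi$, divide by $s$, and apply the implicit function theorem at $\tilde Y=0$, $\nu=\tanh D$. This gives solutions $(Y,\nu,\lambda)$ of (3.1), analytic in $(s,D)$ near $(0,k)$. The shift $\xi\mapsto\xi+\pi$ shows that $\nu$ and $\lambda$ are even in $s$. By induction, the coefficient of $s^j$ in $Y$ is a trigonometric polynomial of degree at most $j$.

**Step 2)** *Expansion of $\nu$ and $\lambda$.* By (3.1), $(\nu-2Y)\overline{\mathcal Z'}$ is the boundary value of $\lambda/\mathcal Z'$, which is holomorphic, even, periodic and real on the real axis. Its imaginary part is $(Y^2-\nu Y)'$, so its real part is $\mathcal K(Y^2-\nu Y)$ plus a constant. This is Babenko's equation (cf. [2]):

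$$\nu\mathcal KY-Y=Y\mathcal KY+\tfrac12\mathcal K(Y^2)+\text{const}.$$

With $B_1=K_1+\frac12K_2$ and $B_2=\frac12(K_1+K_2+K_3)$, its first three Fourier components are

$$
\begin{aligned}
(\nu K_1-1)s&=B_1sY_2+B_2Y_2Y_3+O(s^7),\\
(\nu K_2-1)Y_2&=\tfrac12B_1s^2+B_2sY_3+O(s^6),\\
(\nu K_3-1)Y_3&=B_2sY_2+O(s^5).
\end{aligned}
$$

In this step let $T=\tanh D$, so that $TK_1=1$, $TK_2=1+T^2$ and $TK_3=1+8T^2/(3+T^2)$. We find $Y_2=y_2s^2+O(s^4)$, $Y_3=y_3s^3+O(s^5)$ and $\nu=T+\nu_1s^2+\nu_2s^4+O(s^6)$, where

$$y_2=\frac{3+T^2}{4T^3},\quad y_3=\frac{3+T^2}{8T^2}B_2y_2,\quad\nu_1=\frac{(3+T^2)^2}{8T^3},\quad\nu_2=T(3B_2y_2y_3-2\nu_1K_2y_2^2).$$

Averaging (3.1) gives $\mu:=\lambda-\nu=\mu_1s^2+\mu_2s^4+O(s^6)$, with

$$\mu_1=\frac{T^2-3}{2T},\qquad 2\mu_2=\nu_1(K_1^2+1)+(TK_2^2+4T-4K_2)y_2^2-(K_1^2+2K_1K_2+3)y_2.$$

All these coefficients belong to $\mathbb Q(T)$. As $T\to0$ we have $K_n\sim1/T$, and hence

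$$y_2\sim\tfrac34T^{-3},\quad y_3\sim\tfrac{27}{64}T^{-6},\quad\nu_1\sim\tfrac98T^{-3},\quad\nu_2\sim\tfrac{81}{512}T^{-9},\quad\mu_2\sim-\tfrac{27}{32}T^{-7}.\tag{3.3}$$

**Step 3)** *The wave number.* From now on $T=\tanh k$ and $\tau=T^2$. For $s=0$, system (3.2) is solved by $\kappa=D=k$. Its Jacobian matrix with respect to $(\kappa,D)$ is

$$\begin{pmatrix}3k^2&-k^2(2+\gamma)\\2+1/\alpha&-(3-\tau)\end{pmatrix},\qquad\gamma=\alpha(1-\tau)=\frac{2k}{\sinh2k}<1,$$

with determinant $-2k^2(1-1/\alpha)(1-\gamma)\neq0$. So (3.2) defines even analytic functions $\kappa(s)$ and $D(s)$. Putting $s=ka$ and $\theta=\kappa x$, we obtain $h_a$. It remains to find the order of vanishing of $\kappa-k$.

Solve only the second equation of (3.2), with $\kappa=k$ and $D=k+u(s)$. It reads $\nu+2u=T$, and gives $u=u_1s^2+u_2s^4+O(s^6)$ with

$$(3-\tau)u_1=-\nu_1,\qquad(3-\tau)u_2=-\nu_2-(1-\tau)\nu_1'u_1+T(1-\tau)u_1^2,$$

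where primes denote $d/dT$. With $q=1/k$, the residual in the first equation is $-\alpha k^2\Gamma(s)$, where

$$\Gamma=(T-2u+\mu)(1+qu)^2-T=\Gamma_1s^2+\Gamma_2s^4+O(s^6),$$

$$
\begin{aligned}
\Gamma_1&=2(Tq-1)u_1+\mu_1,\\
\Gamma_2&=2(Tq-1)u_2+q(Tq-4)u_1^2+\mu_2+\big((1-\tau)\mu_1'+2q\mu_1\big)u_1.
\end{aligned}
$$

Inverting the Jacobian matrix, we get

$$\kappa-k=\Big(\frac{\alpha(3-\tau)}{2(1-1/\alpha)(1-\gamma)}+o(1)\Big)\Gamma(s)\qquad\text{as }s\to0.$$

We must therefore show that $\Gamma_1$ vanishes for exactly one value $F_*$, and that $\Gamma_2\ne0$ there.

**Step 4)** *The coefficient $\Gamma_1$.* Since $Tq=1/\alpha$,

$$\Gamma_1=\frac{\alpha P(\tau)-(3+\tau)^2}{4\alpha T^3(3-\tau)},\qquad P(\tau)=(3+\tau)^2-2\tau(3-\tau)^2=9-12\tau+13\tau^2-2\tau^3.$$

Now $\alpha=T^{-1}\operatorname{artanh}T=\sum_{n\ge0}\tau^n/(2n+1)$, so the numerator equals

$$-15\tau+\frac{49}5\tau^2+\frac{128}{105}\tau^3+\sum_{n\ge4}\Big(\frac9{2n+1}-\frac2{2n-5}+\frac{13}{2n-3}-\frac{12}{2n-1}\Big)\tau^n.$$

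All the coefficients after the first are positive, and the sum tends to $+\infty$ as $\tau\to1$. Dividing by $\tau$, we see that there is exactly one zero in $(0,1)$. This defines $F_*$. Numerically $k\approx1.992$ there, a fact we do not use.

**Step 5)** *The coefficient $\Gamma_2$ at $F_*$.* The equation $\Gamma_1=0$ says that

$$\frac1k=Q(T):=\frac{P(T^2)}{T(3+T^2)^2}.$$

If $T$ were algebraic, then $k\ne0$ and $e^{2k}=(1+T)/(1-T)$ would both be algebraic, contrary to the Hermite–Lindemann theorem. So $T$ is transcendental.

Substituting $q=Q(T)$ in $\Gamma_2$ produces an element of $\mathbb Q(T)$, and it is enough to check that this rational function is not identically zero. As $T\to0$, (3.3) gives

$$TQ-1\sim-2T^2,\qquad u_1\sim-\tfrac38T^{-3},\qquad u_2\sim-\tfrac{27}{512}T^{-9}.$$

The last term of $\Gamma_2$ is $O(T^{-5})$. Therefore

$$T^7\,\Gamma_2\longrightarrow\frac{27}{128}-\frac{27}{64}-\frac{27}{32}=-\frac{135}{128}\neq0.\qquad\square$$

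## 4. Reduction to a forced oscillator

In this section $F\ne1$. We take $W=(\zeta,\sigma)$ as unknown, where $\zeta=h_x$. Then

$$h_p=\rho(W):=\sqrt{\frac{1+\zeta^2}{1-2\sigma}}=1+\sigma+O(|W|^2),\qquad v=\frac\zeta{\rho(W)}=\zeta+O(|W|^2),$$

and (2.1) implies

$$v_x=-\sigma_p,\quad\rho_x=\zeta_p,\quad\zeta|_{p=0}=b',\quad\sigma|_{p=1}=\alpha\Big(b+\int_0^1(\rho-1)\,dp\Big).\tag{4.1}$$

Conversely, if $W$ is a small $C^1$ solution of (4.1), then $h=b+\int_0^p\rho$ satisfies $h_x=\zeta$ and solves (2.1).

The differential equations in (4.1) have the form $W_x=M(W)LW$. Here $L(\zeta,\sigma)=(-\sigma_p,\zeta_p)$, and $M$ is the inverse Jacobian matrix of $W\mapsto(v,\rho)$, so that $M(0)=\mathrm{Id}$.

Let $X=L^2(0,1)^2$ and $X^1=H^1(0,1)^2$. To make the boundary conditions linear, set

$$\mathcal T(W)=W+\Big(0,\frac\alpha{\alpha-1}\int_0^1(\rho-1-\sigma)\,dp\Big),\qquad U=\mathcal T(W)+\Big(-b',\frac{\alpha b}{\alpha-1}\Big).$$

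The map $\mathcal T$ is an analytic diffeomorphism near $0$ in $X^1$, tangent to the identity. Its differential is a small rank-one perturbation of the identity and extends to an isomorphism of $X$, analytically in $W$. The boundary conditions become

$$U\in\mathcal D:=\Big\{(U_1,U_2)\in X^1:\ U_1(0)=0,\ U_2(1)=\alpha\int_0^1U_2\Big\}.$$

Since $L$ annihilates constants, (4.1) is equivalent to

$$U_x=LU+R(x,\varepsilon,U).\tag{4.2}$$

Here $R$ is an $X$-valued analytic function of $(U,b,b',b'')$ near $0$ in $\mathcal D\times\mathbb R^3$. It vanishes at $0$, and its linear part is $(-b'',\frac{\alpha}{\alpha-1}b')$. In particular $R\in C^6_b$ as a function of $(x,\varepsilon,U)$.

We use the following non-autonomous centre manifold theorem. Solutions are understood to be continuous in $\mathcal D$ and $C^1$ in $X$.

**Theorem 4.1** (Mielke [13]). *Let $L$ be a closed operator with dense domain $\mathcal D$ in a Hilbert space $X=X_c\oplus X_h$, both summands being closed and invariant. Assume that:*

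- *$X_c\subset\mathcal D$ is finite dimensional, and $L|_{X_c}$ has purely imaginary spectrum;*
- *$\|(L|_{X_h}-is)^{-1}\|\le C/(1+|s|)$ for all $s\in\mathbb R$;*
- *$R(x,\varepsilon,U)\in X$ is defined for $x\in\mathbb R$ and $(\varepsilon,U)$ near $0$ in $\mathbb R\times\mathcal D$, has bounded and uniformly continuous derivatives up to order $n+1$, and satisfies $R(x,0,0)=0$, $D_UR(x,0,0)=0$.*

*Let $\Pi$ be the projection onto $X_c$. Then there is a $C^n_b$ map $\Psi(x,\varepsilon,z)\in X_h\cap\mathcal D$, defined for $x\in\mathbb R$ and small $(\varepsilon,z)\in\mathbb R\times X_c$, with $\Psi(x,0,0)=0$, such that:*

*(i) every small solution, on any interval, of*

$$z'=f(x,\varepsilon,z):=Lz+\Pi R(x,\varepsilon,z+\Psi(x,\varepsilon,z))\tag{4.3}$$

*gives a solution $U=z+\Psi(x,\varepsilon,z)$ of (4.2);*

*(ii) every solution of (4.2) on $\mathbb R$ which stays sufficiently close to $0$ in $\mathcal D$ is of this form.*

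To check the hypotheses on $L$, replace $U_2$ by $w=\int_0^pU_2$. Then $L(U_1,w)=(\mathcal Aw,U_1)$, where $\mathcal A=-d^2/dp^2$ with boundary conditions $w(0)=0$, $w'(1)=\alpha w(1)$. This operator is self-adjoint in $L^2$ and has compact resolvent.

If $\alpha<1$, all its eigenvalues are positive, and we take $X_c=\{0\}$. If $\alpha>1$, its only nonpositive eigenvalue is $-k^2$, with eigenfunction $\Phi$, and we take

$$X_c=\{(U_1,w)=(-kz_2\Phi,\ z_1\Phi)\},\qquad X_h=\{U_1\perp\Phi,\ w\perp\Phi\text{ in }L^2\}.$$

Writing $z=z_1+iz_2$, we have $Lz=ikz$. In both cases

$$\int_0^1(U_1^2+w_p^2)\,dp-\alpha w(1)^2$$

is the square of an equivalent Hilbert norm on $X_h$, for which $L$ is self-adjoint and invertible. This yields the resolvent estimate. So Theorem 4.1 applies with $n=4$.

**Lemma 4.2.** *A small solution $z$ of (4.3) on $\mathbb R$ gives a steady flow, with $\|h\|_{C^{2,1/2}}<\infty$ and $\|\psi-y\|_{C^2}\le C(\varepsilon+\|z\|_\infty)$.*

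*Proof.* On the centre manifold, $W\in X^1$ is a $C^4_b$ function of $(x,\varepsilon,z)$. Both $W$ and $f$ vanish for $(\varepsilon,z)=0$. Along the solution, $W$ and $W_x$ are therefore $O(\varepsilon+\|z\|_\infty)$ in $X^1$ and Lipschitz continuous in $x$. By (4.1) the same holds for $W_p$. The claim follows from $H^1(0,1)\subset C^{1/2}[0,1]$. $\square$

For $F>1$ there is no variable $z$, and Lemma 4.2 with Remark 2.2 proves this case of Theorem 1.1. The exponent is optimal because $\psi-y=-b$ on the bed. From now on $F<1$.

Let $Z(a,\theta)$ be the $X_c$ component of the Stokes wave $h_a$ at phase $\theta$. By Proposition 3.1,

$$(\partial_aZ,\ a^{-1}\partial_\theta Z)=(e^{i\theta},\ ie^{i\theta})+O(a).$$

Thus $ae^{i\theta}\mapsto Z(a,\theta)$ is a $C^1$ diffeomorphism near $0$, with differential $\mathrm{Id}+O(a)$. We use $(a,\theta)$, with $0\le a\le a_0$, as polar coordinates.

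By Theorem 4.1(ii), every translate of a small Stokes wave lies on the centre manifold for $\varepsilon=0$. Hence, for $\varepsilon=0$, the point with coordinates $(x,a,\theta)$ is the Stokes wave $h_a$ at phase $\theta$, whatever $x$ is, and $f(x,0,Z)=\kappa(a)\partial_\theta Z$.

Write $f=f|_{\varepsilon=0}+\varepsilon g$, and decompose $g=g_1\,\partial_aZ+g_2\,a^{-1}\partial_\theta Z$. For $a>0$, equation (4.3) becomes

$$a'=\varepsilon\,g_1(x,\varepsilon,a,\theta),\qquad\theta'=\kappa(a)+\frac\varepsilon a\,g_2(x,\varepsilon,a,\theta),\qquad g_1,g_2\in C^3_b.\tag{4.4}$$

The first equation alone would allow $a$ to drift out of the neighbourhood over distances of order $1/\varepsilon$. We now look for a solution which never does so.

## 5. The boundary value problem for a single wave

Assume (h), with $r_0$ and $c_0$ small. The constants $c,C$ do not depend on $r,\delta,\varepsilon$ or $c_0$. Let

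$$\ell(a)=2\pi/\kappa(a),\qquad\omega=r^{2m-1}.$$

By Proposition 3.1 there is a sign $\iota\in\{1,-1\}$ such that

$$c\,\omega\le\iota\,\ell'(a)\le C\omega\qquad\text{for }r/4\le a\le3r.\tag{5.1}$$

We call an interval $[t,t']$ *admissible* if $t'-t=\ell(A)$ for some $A\in[r-8\delta,r+8\delta]$. We call $A$ its *nominal amplitude*.

**Lemma 5.1.** *On every admissible interval, (4.4) has a unique solution with $\theta(t)=0$, $\theta(t')=2\pi$ and $a(t)\in[r/2,2r]$. It is of class $C^2$ in $(x,t,t')$, and for $x\in[t,t']$*

$$|a(x)-A|\le\delta/4,\qquad|a(x)-a(t)|\le C\varepsilon,\qquad|t'-t-\ell(a(t))|\le C\varepsilon/r.$$

*Proof.* Since $\varepsilon/r$ is small, $\theta'\ge k/2$ for $a\in[r/4,3r]$, and we can use $\theta$ as independent variable. In the unknowns $(x,a/r)$, the resulting vector field differs by $O(\varepsilon/r)$ in $C^1$ from $(1/\kappa(a),0)$, which is bounded in $C^2$.

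Consider the solution starting from $x=t$, $a=\bar a\in[r/2,2r]$ at $\theta=0$. By Gronwall's lemma it satisfies $|a-\bar a|\le C\varepsilon$, and it reaches $\theta=2\pi$ at a point $t^+(t,\bar a)$ with

$$t^+=t+\ell(\bar a)+O(\varepsilon/r),\qquad\partial_{\bar a}t^+=\ell'(\bar a)+O(\varepsilon/r^2).$$

By (h), $\varepsilon/r^2\le c_0\omega$ and $\varepsilon/r\le c_0\omega\delta$. Hence $\iota\,\partial_{\bar a}t^+\ge c\,\omega$ and $|t^+(t,A)-t'|\le Cc_0\omega\delta$. So the equation $t^+=t'$ has a unique root $\bar a$, and $|\bar a-A|\le Cc_0\delta$.

As $\varepsilon\le c_0\delta$, the estimates follow for small $c_0$. The regularity follows from the implicit function theorem. $\square$

## 6. The action $\varphi(t,t')$ and its derivatives

On the centre manifold, $h=b+\int_0^p\rho\in H^2(0,1)$ and $v\in H^1(0,1)$ are $C^4_b$ functions of $(x,\varepsilon,a,\theta)$. For fixed $\varepsilon$, we consider in the variables $(x,a,\theta)$ the function and the one-form

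$$\mathcal H=\frac12\int_0^1\Big(v^2h_p-\frac{(h_p-1)^2}{h_p}\Big)dp+\frac\alpha2\eta^2,\qquad\Lambda=\int_0^1(v\,dh)\,dp-\mathcal H\,dx.$$

Take a $C^2$ family of solutions of (4.4), and denote by a dot the derivative with respect to the parameter at fixed $x$. Since $\dot h=0$ at $p=0$, equations (2.1) give

$$\dot{\mathcal H}=\int_0^1(h_x\dot v-\sigma\dot h_p)\,dp+\alpha\eta\dot\eta=\int_0^1(h_x\dot v-v_x\dot h)\,dp.\tag{6.1}$$

Consequently the parameter derivative of $\int_0^1vh_x\,dp-\mathcal H$ equals $\frac d{dx}\int_0^1v\dot h\,dp$. Integrating in $x$, we obtain the first variation formula: for a family of solution arcs $\mathcal C_s$, with endpoints $P_0(s)$ and $P_1(s)$ in $(x,a,\theta)$ space,

$$\frac d{ds}\int_{\mathcal C_s}\Lambda=\Lambda\Big(\frac{dP_1}{ds}\Big)-\Lambda\Big(\frac{dP_0}{ds}\Big).\tag{6.2}$$

This formula is unchanged if an exact form is added to $\Lambda$.

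**Lemma 6.1.** *Up to an exact form, $\Lambda=I\,d\theta-E\,dx$, where*

$$|I-I_0(a)|+|E-E_0(a)|\le C\varepsilon a,\qquad|\partial_aE-E_0'(a)|\le C\varepsilon.$$

*Here $I_0(0)=E_0(0)=0$ and $\kappa I_0'=E_0'=k^2\|\Phi\|_{L^2}^2\,a+O(a^2)$.*

*Proof.* Write $\Lambda=\Lambda_1dx+\Lambda_2da+\Lambda_3d\theta$. The coefficients are $C^3_b$ in $(x,\varepsilon,a,\theta)$. At $a=0$ the state does not depend on $\theta$, so there $\Lambda_3=0$ and $\Lambda_1$ is independent of $\theta$.

Subtracting the differential of $\int_0^a\Lambda_2\,da+\int_0^x\Lambda_1|_{a=0}\,dx$ leaves $I\,d\theta-E\,dx$, with

$$I=\Lambda_3-\int_0^a\partial_\theta\Lambda_2\,da,\qquad E=\Lambda_1|_{a=0}-\Lambda_1+\int_0^a\partial_x\Lambda_2\,da.$$

These functions are $C^2_b$ and vanish at $a=0$. This gives the two estimates, with $I_0,E_0$ the values for $\varepsilon=0$.

For $\varepsilon=0$ the state is independent of $x$, so $E_0=\mathcal H$. Applying (6.1) to the translates of a Stokes wave shows that $E_0$ depends on $a$ alone. At $\theta=\pi/2$ we have $h-p=O(a^2)$ and $v=-ka\Phi+O(a^2)$. Hence $E_0=\frac12k^2\|\Phi\|_{L^2}^2a^2+O(a^3)$, and this expansion can be differentiated.

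Finally, apply (6.2) to the Stokes arcs from $(0,a,0)$ to $(\theta_1/\kappa(a),a,\theta_1)$, with parameter $a$. We get $\int_0^{\theta_1}\partial_aI_0\,d\theta=\theta_1E_0'/\kappa$ for every $\theta_1$. So $\partial_aI_0=E_0'/\kappa$, and $I_0$ too depends on $a$ alone. $\square$

For an admissible interval we define

$$\varphi(t,t')=\int_t^{t'}(I\theta'-E)\,dx$$

along the solution of Lemma 5.1. Its counterpart for the flat bed is the function $\varphi_0$ given by $\varphi_0(\ell(A))=2\pi I_0(A)-\ell(A)E_0(A)$. Since $2\pi I_0'=\ell E_0'$,

$$\varphi_0'(\ell(A))=-E_0(A).\tag{6.3}$$

In particular $\iota\varphi_0$ is concave, by (5.1).

**Proposition 6.2.** *The function $\varphi$ is of class $C^1$, and*

$$\partial_t\varphi=E(t,a(t),0),\qquad\partial_{t'}\varphi=-E(t',a(t'),0),\qquad|\varphi(t,t')-\varphi_0(t'-t)|\le C\varepsilon r.$$

*Moreover $\partial_aE>0$ for $a\in[r/2,2r]$.*

*Proof.* The derivatives are given by (6.2), because $\theta$ is fixed at both endpoints.

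Let $\bar a=a(t)$. Lemmas 5.1 and 6.1, together with $I_0',E_0'=O(r)$, give

$$\varphi(t,t')=2\pi I_0(\bar a)-(t'-t)E_0(\bar a)+O(\varepsilon r).$$

Now $t'-t=\ell(\bar a)+O(\varepsilon/r)$, while $E_0$ and $\varphi_0'$ are $O(r^2)$. So both $\varphi(t,t')$ and $\varphi_0(t'-t)$ equal $\varphi_0(\ell(\bar a))+O(\varepsilon r)$.

Lastly, $\partial_aE\ge cr-C\varepsilon>0$. $\square$

## 7. Oscillating flows on the whole line

Fix $n\ge1$, and consider the partitions

$$-n\ell(r)=t_0<t_1<\dots<t_{2n}=n\ell(r)$$

into $2n$ admissible intervals. They form a nonempty compact set, on which

$$S(t_1,\dots,t_{2n-1})=\iota\sum_{i=0}^{2n-1}\varphi(t_i,t_{i+1})$$

attains its maximum. For $F_*<F<1$ we have $\iota=1$, and the action is maximized as in [17, 18]. For $F<F_*$ it is minimized, as in Nehari's original method.

Fix a maximizing partition, and let $A_i$ be the nominal amplitude of $[t_i,t_{i+1}]$. The mean of the lengths is $\ell(r)$, so

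$$\min_iA_i\le r\le\max_iA_i.\tag{7.1}$$

Juxtaposing the solutions of Lemma 5.1, we obtain a phase which is continuous modulo $2\pi$, and an amplitude $a(x)$ which may jump at the nodes. We first compare adjacent intervals.

**Lemma 7.1.** *For $1\le i\le 2n-1$ we have $|A_i-A_{i-1}|\le\delta/2$. If $A_{i-1},A_i\in(r-8\delta,r+8\delta)$, then $a$ is continuous at $t_i$.*

*Proof.* By Proposition 6.2,

$$\iota\,\partial_{t_i}S=E(t_i,a(t_i^+),0)-E(t_i,a(t_i^-),0),$$

which has the sign of $a(t_i^+)-a(t_i^-)$.

Suppose $A_i-A_{i-1}>\delta/2$. Then $a(t_i^+)>a(t_i^-)$ by Lemma 5.1, so a small displacement of $t_i$ in the direction $\iota$ increases $S$. By (5.1) it raises $A_{i-1}$ and lowers $A_i$, hence it preserves admissibility. This contradicts maximality. The case $A_{i-1}-A_i>\delta/2$ is symmetric.

Under the last assumption $t_i$ can be moved in both directions, so $\partial_{t_i}S=0$. $\square$

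Next we compare distant intervals. The bound does not depend on $n$.

**Lemma 7.2.** *If $c_0$ is small enough, then $\max_iA_i-\min_iA_i<7\delta$.*

*Proof.* Suppose not, and let $\underline A=\min_iA_i$. Put $N=\lceil C_1/(\omega\delta)\rceil$, where $C_1\ge2$ will be fixed in Step 2, independently of $c_0$. By (h),

$$N\varepsilon\le2C_1c_0\delta.\tag{7.2}$$

**Step 1)** *There are two blocks of $N$ consecutive intervals whose nominal amplitudes lie in $[\underline A+\delta,\underline A+2\delta]$ and in $[\underline A+5\delta,\underline A+6\delta]$ respectively.*

By Lemma 7.1, between a minimum and a maximum of $(A_i)$ there is a run of consecutive intervals with $\underline A<A_i<\underline A+7\delta$, such that $A_i\le\underline A+\delta/2$ at one end and $A_i\ge\underline A+13\delta/2$ at the other. By the same lemma, $a$ is continuous along this run. Since $|a-A_i|\le\delta/4$, it takes the values $\underline A+3\delta/2$ and $\underline A+11\delta/2$.

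Start from an interval where one of these two values is taken. Over $N$ consecutive intervals of the run, $a$ varies by at most $CN\varepsilon$, which is at most $\delta/4$ by (7.2). So their nominal amplitudes stay within $\delta/2$ of that value. In particular no end of the run is reached, and the claim follows.

**Step 2)** *One wave can be transferred between the blocks.*

Let $L_1$ and $L_2$ be the lengths of the two blocks. Then $L_j=N\ell(\bar A_j)$, with $\bar A_j$ in the corresponding range of Step 1. For real $y$ with $|y-N|\le1$,

$$|L_j/y-L_j/N|\le C/N\le C\omega\delta/C_1.$$

By (5.1) we can fix $C_1$ so large that $L_j/y=\ell(\hat A_j(y))$ with $|\hat A_j(y)-\bar A_j|\le\delta$. Thus

$$\underline A\le \hat A_1(y)\le\underline A+3\delta,\qquad\underline A+4\delta\le \hat A_2(y)\le\underline A+7\delta\le\max_iA_i.\tag{7.3}$$

Divide the first block into $N-\iota$ equal intervals and the second into $N+\iota$, leaving all the other intervals where they are. By (7.3) the new partition is admissible, and it still has $2n$ intervals.

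**Step 3)** *The transfer increases $S$.*

Let $G_j(y)=y\,\varphi_0(L_j/y)$. By (6.3), $G_j'(y)=2\pi I_0(\hat A_j(y))$. By Proposition 6.2 and the concavity of $\iota\varphi_0$, the $j$-th block originally contributed at most $\iota G_j(N)+CN\varepsilon r$ to $S$. Therefore

$$
\begin{aligned}
S_{\rm new}-S_{\rm old}&\ge\iota\big[G_2(N+\iota)-G_2(N)\big]+\iota\big[G_1(N-\iota)-G_1(N)\big]-CN\varepsilon r\\
&\ge2\pi\big[I_0(\underline A+4\delta)-I_0(\underline A+3\delta)\big]-CN\varepsilon r\\
&\ge(c-CC_1c_0)\,r\delta,
\end{aligned}
$$

where we used (7.3), the bound $I_0'\ge cr$, and (7.2). For small $c_0$ this is positive, which contradicts maximality. $\square$

*Proof of Theorem 2.1.* By (7.1) and Lemma 7.2, $|A_i-r|<7\delta$ for all $i$. By Lemma 7.1 the amplitude has no jumps. So for every $n$ we have a solution of (4.4) on $[-n\ell(r),n\ell(r)]$ with $|a-r|\le8\delta$.

Along a subsequence the values at $x=0$ converge, the phase being taken modulo $2\pi$. By continuous dependence, the solution issuing from the limit exists on $\mathbb R$ and satisfies $|a-r|\le8\delta$. Lemma 4.2 turns it into a steady flow with $\|\psi-y\|_{C^2}\le Cr$.

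On the centre manifold $\eta=\eta_a(\theta)+O(\varepsilon)$, whence $|\eta-\eta_r(\theta)|\le C\delta$. By (4.4),

$$|\theta'-\kappa(r)|\le C\omega\delta+C\varepsilon/r\le C\omega\delta.$$

Remark 2.2 extends the result to all beds with $\|b\|\le\varepsilon$. $\square$

It remains to prove that the subcritical exponents in Theorem 1.1 are optimal. For this it is enough to consider the resonant periodic bed.

**Theorem 7.3.** *Let $F<1$ and $b=\varepsilon\cos kx$. There is $c>0$ such that, for all small $\varepsilon>0$, every steady flow satisfies $\|\psi-y\|_{C^2}\ge c\,\varepsilon^{1/(2m+1)}$.*

*Proof.* We apply Section 4 with $\beta=\cos kx$. Let $\mathcal M=\|\psi-y\|_{C^2}$. Then $\mathcal M\ge\varepsilon$, and we may assume that $\mathcal M$ is small. By Theorem 4.1(ii), the flow comes from a solution of (4.3) with $|z|\le C\mathcal M$. In the coordinate $\hat z=ae^{i\theta}$,

$$\hat z'=i\kappa(|\hat z|)\hat z+\varepsilon g(x,0,0)+O(\varepsilon \mathcal M)=ik\hat z+\varepsilon g(x,0,0)+O(\mathcal M^{2m+1}+\varepsilon \mathcal M).$$

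Projecting the linear part of $R$ onto $X_c$, we find

$$\|\Phi\|_{L^2}^2\;g(x,0,0)=\frac{\alpha\beta'}{\alpha-1}\int_0^1p\,\Phi\,dp+\frac{i\beta''}k\int_0^1\Phi\,dp.$$

The mean value of the right-hand side times $e^{-ikx}$ is

$$\frac{ik}2\int_0^1\Big(\frac{\alpha p}{\alpha-1}-1\Big)\Phi\,dp=\frac{i\,\Phi'(0)}{2k}\ne0,$$

where we integrated by parts using $\Phi''=k^2\Phi$ and $\Phi'(1)=\alpha\Phi(1)$.

On the other hand, $(e^{-ikx}\hat z)'$ has mean value zero, because $\hat z$ is bounded. Hence $\varepsilon\le C(\mathcal M^{2m+1}+\varepsilon \mathcal M)$, and the claim follows since $\mathcal M$ is small. $\square$
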